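\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,bm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ba}{\bm{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\LIP}{LIP}
\DeclareMathOperator{\Lock}{Lock}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\gir}{gir}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}
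\title[Prevalence of periodic maximizing measures]{Prevalence of periodic maximizing measures for subexponential moduli and for smooth potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a prevalent potential has a unique maximizing measure, which is periodic and stable under perturbation, in two settings. The first consists of Lipschitz functions on a subshift of finite type, for metrics in which the diameters $a_n$ of cylinders satisfy $a_{n+1}/a_n\le 1-500(\log n)/n$. This allows $a_n$ to decay as slowly as $\exp(-300\log^2 n)$, whereas the conclusion fails for every polynomial rate. It strengthens the theorems of Ding--Li--Zhang and Hao--Koval--Li, which require superexponential and exponential decay respectively. The second consists of $C^r$ functions, $1\le r\le\infty$, over an arbitrary $C^1$ expanding map of a closed manifold of any dimension. This establishes the Hunt--Ott conjecture (in the sense of prevalence) and the Yuan--Hunt conjecture for such maps in each class $C^r$.
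\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Numerical experiments led B.~R.~Hunt and E.~Ott \cite{HO96} to conjecture that, for a chaotic system, the time averages of almost every smooth function are maximized on a periodic orbit. G.~Yuan and B.~R.~Hunt \cite{YH99} made the corresponding conjecture for an open and dense set of functions. In infinite dimensions, ``almost every'' is usually understood as prevalence \cite{HSY92}; see \cite{Boc18}.

Let $V$ be a completely metrizable topological vector space. A Borel set $S\subseteq V$ is \emph{prevalent} if there is a compactly supported Borel probability measure $\P$ on $V$ such that $\P\{g: f_0+g\in S\}=1$ for every $f_0\in V$. Prevalent sets are dense.

Let $T$ be a continuous map of a compact metric space $(X,d)$. We write $\nu(f)=\int f\,d\nu$, and we denote by $\beta(f)$ the maximum of $\nu(f)$ over the $T$-invariant probability measures $\nu$. A measure attaining it is \emph{$f$-maximizing}. The space $\Lip(X,d)$ carries the norm $\|f\|_{\Lip}=\|f\|_\infty+\LIP(f)$, where $\LIP(f)$ is the best Lipschitz constant. Its closed subspace $\lip(X,d)$ consists of the functions with $|f(x)-f(y)|=o(d(x,y))$ uniformly as $d(x,y)\to0$. A Lipschitz function $f$ has the \emph{locking property} if there is a periodic orbit $\cO$ whose invariant measure $\nu_\cO$ is the unique maximizing measure of every function near $f$ in $\Lip(X,d)$. These functions form an open set $\Lock(X,d)$.

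Let $(\Sigma,\sigma)$ be a one-sided subshift of finite type. Given a strictly decreasing sequence $\ba=\{a_n\}$ tending to zero, put $d_{\ba}(x,y)=a_n$, where $n\ge1$ is the first position at which $x$ and $y$ differ.

\begin{theorem}[Main Theorem]\label{t:shift}
Let $(\Sigma,\sigma)$ be a one-sided subshift of finite type, and let $\ba$ be a strictly decreasing sequence of positive numbers such that
\begin{equation}\label{e:decay}
\frac{a_{n+1}}{a_n}\le 1-\frac{500\log n}{n}\qquad\text{for all large }n.
\end{equation}
Then $\Lock(\Sigma,d_{\ba})$ is prevalent in $\Lip(\Sigma,d_{\ba})$, and its intersection with $\lip(\Sigma,d_{\ba})$ is prevalent in $\lip(\Sigma,d_{\ba})$.
\end{theorem}

For the full shift on two symbols, prevalence was proved by J.~Bochi and Y.~Zhang \cite{BZ16} when $a_{n+1}/a_n=O(2^{-2^{n+2}})$, and by J.~Ding, Z.~Li, and Y.~Zhang \cite[Theorems~1.1 and~1.2]{DLZ24} when $a_{n+1}/a_n=O(\theta^n)$ with $\theta<1/4$. Recently Z.~Hao, I.~Koval, and Z.~Li \cite[Theorem~1.1]{HKL26} treated the standard metrics $a_n=\theta^n$ on subshifts of finite type. Condition \eqref{e:decay} covers all these cases. It also covers $a_n=\exp(-n^\gamma)$ for every $\gamma>0$, and $a_n=\exp(-300\log^2n)$. For these sequences the space $\Lip(\Sigma,d_{\ba})$ contains all functions that are H\"older for a standard metric.

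Apart from the constant and the factor $\log n$, the right-hand side of \eqref{e:decay} cannot be improved. Y.~Jiang, Z.~Li, and Y.~Sun \cite{JLS26} found a Dini modulus for which the Fibonacci measure maximizes an open set of potentials. The next proposition is in the same spirit. In it, $a_{n+1}/a_n=1-(s+o(1))/n$.

\begin{prop}\label{p:poly}
Let $\Sigma=\{0,1\}^\N$ and $a_n=(n+1)^{-s}$, where $s>0$ is arbitrary. Then $\Lip(\Sigma,d_{\ba})$ contains a nonempty open set of functions with no periodic maximizing measure.
\end{prop}

Our second theorem concerns smooth potentials, for which the conjectures were first made.

\begin{theorem}\label{t:smooth}
Let $T$ be a $C^1$ expanding map of a closed connected smooth manifold $M$ with Riemannian distance $d$. For each $r\in\N\cup\{\infty\}$, the set $\Lock(M,d)\cap C^r(M)$ is open and prevalent, hence dense, in $C^r(M)$. Moreover, $\Lock(M,d^\alpha)$ is prevalent in the H\"older space $\Lip(M,d^\alpha)$ for each $\alpha\in(0,1]$.
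\end{theorem}

Density was proved by G.~Contreras \cite{Co16} for Lipschitz potentials and by W.~Huang, Z.~Lian, X.~Ma, L.~Xu, and Y.~Zhang \cite{HLMXZ} for $C^1$ potentials. For $r\ge2$, R.~Gao, W.~Shen, and R.~Zhang \cite{GSZ25} obtained topological and probabilistic typicality for real analytic expanding maps of the circle, and for a residual set of $C^r$ ones. They record that the Yuan--Hunt conjecture for $r\ge2$ remained open even on the circle. To our knowledge, the density statement in Theorem~\ref{t:smooth} is new for every $r\ge2$. The authors of \cite{HKL26} announce further work on non-symbolic settings. We do not treat analytic potentials, which \cite{GSZ25} covers on the circle, nor invertible hyperbolic systems.

\smallskip
\textbf{Main ideas of the proof.} We add a random series to the potential, as in \cite{BZ16,DLZ24}. Instead of estimating the gap between the two best cycles of a graph, we use convexity of $\beta$, in the manner of the isolation lemma \cite{MVV87}. It shows that almost maximizing measures are close to the maximizing measure $\mu$. The rest is a study of $K=\supp\mu$.

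For Theorem~\ref{t:shift} we take exponentially distributed coefficients, which avoids any union bound over words. If $\mu$ is not periodic, an entropy argument gives cycles of polynomial length in the Rauzy graphs of $K$, and repeated halving of these cycles gives a contradiction.

Smooth perturbations are too small at fine scales for this argument. However, they still force all closed pseudo-orbits in $K$ to have exactly the same frequencies at a coarser scale. We deduce that an infinite $K$ would have linear complexity along a sequence of scales. We then find boundedly many orbit segments in $K$ whose alternating Birkhoff sum is very small for the potential, but is detected to first order by a smooth function. This has probability zero.

Several ingredients come from earlier work. The halving of cycles is from \cite{HLMXZ}, and Lemma~\ref{l:BQ} is due to X.~Bressaud and A.~Quas \cite{BQ07}. Section~\ref{s:locking} follows \cite{YH99,CLT01,Co16}. Our statements on frequencies are related to the uniform-concentration principle of \cite{HKL26}, where zero entropy and a reduction to countably many sets of small entropy also appear. Transversality on such sets is used in \cite{GSZ25}, following \cite{Ts01}. The bipartite graph in Section~\ref{s:proof_smooth} is a metric version of the extension graph of a word \cite{B+15}.

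\smallskip
Section~\ref{s:prelim} fixes notation. Section~\ref{s:concrete} reduces the two theorems to statements on random series, and Section~\ref{s:locking} gives criteria for locking. The symbolic case is completed in Section~\ref{s:proof_shift} and the smooth case in Sections~\ref{s:random}--\ref{s:proof_smooth}. Section~\ref{s:poly} proves Proposition~\ref{p:poly}.

\section{Preliminaries}\label{s:prelim}

We write $S_nf=\sum_{i<n}f\circ T^i$, and $\Delta(\nu)=\beta(f)-\nu(f)$ when $f$ is understood. The notation $A\lesssim B$ means $A=O(B)$. Balls are closed unless stated otherwise.

\subsection{Subshifts and Rauzy graphs}
Let $\cA$ be the alphabet of $\Sigma$, and let $m_0$ bound the lengths of the forbidden words. Let $\var_nf$ be the largest oscillation of $f$ on a cylinder $[w]$ of length $n$. Thus $\var_nf\le\LIP(f)a_n$. We abbreviate $\nu([w])$ to $\nu(w)$.

For a subshift $K$, let $L_n(K)$ be its set of words of length $n$, and let $L(K)=\bigcup_nL_n(K)$. The \emph{Rauzy graph} $G_n(K)$ has vertex set $L_n(K)$, and each word in $L_{n+1}(K)$ is an arc from its prefix to its suffix. The length $\gir(n)$ of its shortest directed cycle is nondecreasing in $n$.

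\begin{lemma}\label{l:walk}
If a directed graph has no cycle of length at most $j$, then a walk through at most $j$ vertices has distinct vertices and is determined by their set.
\end{lemma}
\begin{proof}
A repeated vertex gives a short cycle. If a second walk visits the same vertices in another order, one of its arcs goes backwards along the first walk, which again gives a short cycle.
\end{proof}

\subsection{Expanding maps}
By an \emph{expanding system} we mean a compact set $X\subseteq\R^D$, a metric $d$ on $X$ that is bi-Lipschitz equivalent to the Euclidean one, and an open map $T\colon X\to X$ such that
\[
d(Tx,Ty)\le\Lambda d(x,y)\ \text{ always},\qquad d(Tx,Ty)\ge\lambda d(x,y)\ \text{ if }d(x,y)\le\ve_0 .
\]
Here $1<\lambda\le\Lambda$, $\Lambda\ge e$, and $\ve_0>0$. A \emph{closed $\rho$-chain} of length $q$ is a sequence $(x_i)_{i\in\Z/q\Z}$ with $d(Tx_i,x_{i+1})\le\rho$ for all $i$. Its \emph{empirical measure} is $\omega=q^{-1}\sum_i\delta_{x_i}$.

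We use two standard facts \cite[Chapter~4]{PU10}. After decreasing $\ve_0$, every backward orbit of a point $x$ extends to contracting inverse branches on $B(x,\ve_0)$. Also, for small $\rho$, every closed $\rho$-chain is shadowed within $O(\rho)$ by a point fixed by $T^q$.

\subsection{Sub-actions}
The following is the Ma\~n\'e lemma \cite{Bou01,CLT01}. We recall the proof because we do not assume transitivity.

\begin{lemma}\label{l:mane}
Let $f$ be Lipschitz on an expanding system, or on $(\Sigma,d_{\ba})$ with $\sum a_n<\infty$. There is a continuous function $u$ such that
\[
F:=f-\beta(f)+u-u\circ T\le0 .
\]
In the first case $u$ is Lipschitz. In the second case $\var_nF\le2\sum_{k\ge n}\var_kf$ for $n>m_0$. In both cases $F=0$ on the support of every $f$-maximizing measure.
\end{lemma}
\begin{proof}
Put $u(x)=\sup\{S_n(f-\beta(f))(y): n\ge0,\ T^ny=x\}$. Cover the space by finitely many small sets. By taking last returns, any orbit segment splits into boundedly many single steps and boundedly many pieces that start and end in the same set. Each such piece is followed by a periodic orbit with summable errors. Hence $u$ is bounded, and clearly $F\le0$. Pulling two nearby points back along the same inverse branches shows that $u$ is Lipschitz in the first case, and that $\var_nu\le\sum_{k>n}\var_kf$ for $n\ge m_0$ in the second. The last assertion holds because $\nu(F)=-\Delta(\nu)$.
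\end{proof}

\section{Concrete formulations of Theorems~\ref{t:shift} and~\ref{t:smooth}}\label{s:concrete}

\begin{theorem}\label{t:shift'}
Assume \eqref{e:decay}. Let $b_m=m^{-3}a_m$, let the variables $Y_w$ be independent with density $e^{-|y|}/2$, and put
\[
g=\sum_{m\ge1}b_m\sum_{w\in L_m(\Sigma)}Y_w\one_{[w]} .
\]
For every $f_0\in\Lip(\Sigma,d_{\ba})$, almost surely $f_0+g\in\Lock(\Sigma,d_{\ba})$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:shift} assuming Theorem~\ref{t:shift'}]
Let $C=\log(3\card\cA)$. The probability that $|Y_w|>Cm$ for some $w$ of length $m$ is at most $3^{-m}$. Otherwise the $m$-th term of $g$ is locally constant and has Lipschitz norm $O(m^{-2})$. So $g$ almost surely converges in $\lip(\Sigma,d_{\ba})$. The event that $|Y_w|\le C|w|$ for all $w$ has probability at least $1/2$, and on it $g$ ranges over a compact set. The law of $g$ conditioned on this event proves both assertions.
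\end{proof}

\begin{theorem}\label{t:smooth'}
Let $(X,d,T)$ be an expanding system and $r\in\N$. There are $g_j\in C_c^\infty(\R^D)$ with $\sum_j\|g_j\|_{C^r}<\infty$ and with the following property. Let $g=\sum_jY_jg_j$, where the $Y_j$ are independent and uniform on $[-1,1]$. Then for every $f_0\in\Lip(X,d)$, almost surely $f_0+g\in\Lock(X,d)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:smooth} assuming Theorem~\ref{t:smooth'}]
Embed $M$ smoothly in some $\R^D$ and use an adapted metric, so that $T$ is an expanding system. For finite $r$ the law of $g$ has compact support in $C^r(M)$. This settles $C^r(M)$ and $\Lip(M,d)$. For $\alpha<1$, the space $(M,d^\alpha)$ has a bi-Lipschitz embedding in a Euclidean space by Assouad's theorem \cite{As83}, so the same argument applies.

It remains to treat $r=\infty$. For each $k\ge2$, take the series $g^{(k)}$ given by Theorem~\ref{t:smooth'} with $r=k$, independently for different $k$. Since $\Lock$ is a cone, we may rescale so that the $C^k$ norms of its terms have sum at most $2^{-k}$. The closure $\mathcal B_k$ of $\{\|f\|_{C^2(M)}\le k\}$ in $\Lip(M,d)$ is compact. Since $\Lock$ is open, each $f\in\mathcal B_k$ has an $\eta_f>0$ such that, with probability at least $1-2^{-k}$, the ball of radius $2\eta_f$ about $f+g^{(k)}$ lies in $\Lock$. By compactness, some finite truncation $\tilde g^{(k)}$ satisfies
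\[
\P\{f+\tilde g^{(k)}\in\Lock\}\ge1-2^{-k}\qquad\text{for all }f\in\mathcal B_k .
\]
The law of $\tilde g=\sum_k\tilde g^{(k)}$ has compact support in $C^\infty(M)$. If $f_0\in C^\infty(M)$, then $f_0+\tilde g-\tilde g^{(k)}$ surely lies in $\mathcal B_k$ for large $k$, and it is independent of $\tilde g^{(k)}$. Hence $\P\{f_0+\tilde g\in\Lock\}\ge1-2^{-k}$ for all large $k$.
\end{proof}

\section{Criteria for the locking property}\label{s:locking}

Let $\cO$ be a periodic orbit of period $p$. In $\Sigma$, let $U_m(\cO)$ be the union of the cylinders of length $m$ that meet $\cO$. We call it a \emph{tube} if the points of $\cO$ have distinct prefixes of length $m-1$. In an expanding system, a \emph{tube} is the $\rho$-neighborhood of $\cO$, where $\rho\le\ve_0$ and $(\Lambda+1)\rho$ is less than all distances between distinct points of $\cO$.

If $x,\dots,T^{\ell-1}x$ lie in a tube $U$, then $x$ follows a single point $y\in\cO$. In the symbolic case $x$ and $y$ share their first $\ell+m-1$ symbols. In the expanding case $d(T^ix,T^iy)\le\lambda^{i+1-\ell}\rho$ for $i<\ell$. In particular, $\nu_\cO$ is the only invariant probability measure carried by $U$.

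Suppose that $h-\nu_\cO(h)$ has sum at most $C_1\ge0$ along every orbit segment in $U$, and is everywhere at most $C_2\ge0$. Cutting orbits at their visits to the complement $U^c$ gives
\begin{equation}\label{e:runs}
\nu(h)-\nu_\cO(h)\le(C_1+C_2)\,\nu(U^c)\qquad\text{for all invariant }\nu .
\end{equation}

\begin{lemma}\label{l:line}
In either setting of Lemma~\ref{l:mane}, let $U$ be a tube around $\cO$. Let $\varphi$ be Lipschitz, with $\varphi=\max\varphi$ on $\cO$ and $\sup_{U^c}\varphi<\max\varphi$. Then each line $f+\R\varphi$ contains at most one function that is maximized by $\nu_\cO$ and does not have the locking property.
\end{lemma}
\begin{proof}
For Lipschitz $h$, inequality \eqref{e:runs} holds with $C_1+C_2\lesssim\|h\|_{\Lip}$. Also $\nu(\varphi)-\nu_\cO(\varphi)\le-c\,\nu(U^c)$ for some $c>0$. So if $\nu_\cO$ maximizes $f+t\varphi$ and $t'>t$, then $\nu_\cO$ is the unique maximizing measure of $f+t'\varphi+h$ for all small $h$.
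\end{proof}

\begin{lemma}\label{l:boost}
Let $f\in\Lip(\Sigma,d_{\ba})$, let $F$ be as in Lemma~\ref{l:mane}, and put $\epsilon_n=\sum_{k\ge n}\var_kF$. Suppose that $U=U_m(\cO)$ is a tube, that $F\ge-\epsilon_n$ on $\cO$, and that $s>(p+n+2)\epsilon_n$. Then $\nu_\cO$ is the unique maximizing measure of $f+s\one_U$.
\end{lemma}
\begin{proof}
Let a segment in $U$ start at $x$ and follow $y\in\cO$. Consider the terms $F(\sigma^ix)-F(\sigma^iy)$. Those for which the two points share at least $n$ symbols have sum at most $\epsilon_n$. There are at most $n$ others, and each is at most $\epsilon_n$ because $F\le0$. The terms $F(\sigma^iy)-\nu_\cO(F)$ have sum at most $p\epsilon_n$. Thus \eqref{e:runs} holds for $F$ with $C_1=(p+n+1)\epsilon_n$ and $C_2=\epsilon_n$.
\end{proof}

\section{Proof of Theorem~\ref{t:shift'}}\label{s:proof_shift}

Fix $f_0$ and put $f=f_0+g$. A convex function of one variable is differentiable almost everywhere. So, by Fubini's theorem, almost surely $t\mapsto\beta(f+t\one_{[w]})$ is differentiable at $0$ for every $w$. All maximizing measures then agree on cylinders (cf.\ \cite{Mo21}). The unique one, $\mu=\mu_f$, is ergodic.

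Let $U$ be a union of at most $p$ cylinders of length $m$. The form of the density gives, for every measurable $\Phi\ge0$ and $s\in\R$,
\begin{equation}\label{e:quasi}
e^{-p|s|/b_m}\,\E\Phi(f)\le\E\Phi(f+s\one_U)\le e^{p|s|/b_m}\,\E\Phi(f).
\end{equation}
Put $s_m=m^{-20}b_m=m^{-23}a_m$. For $w\in L_m(\Sigma)$, define
\[
R_w=\sup_\nu\bigl\{\mu(w)-\nu(w)-\Delta(\nu)/s_m\bigr\}\ge0,
\]
where $\nu$ ranges over the invariant probability measures.

\begin{prop}\label{p:isolation}
Almost surely, the following hold for all large $m$.
\begin{enumerate}
\item[(i)] $\sum_{w\in L_m(\Sigma)}R_w\le m^{-18}$.
\item[(ii)] If $\cO$ has period at most $m^{18}$ and $\nu_\cO$ is the unique maximizing measure of $f+s_m\one_{U_m(\cO)}$, then $\mu=\nu_\cO$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Let $f_w=f-s_m\one_{[w]}$. Since $\beta(f_w)\le\beta(f)-s_m\mu_{f_w}(w)$, we have
\[
R_w=\mu(w)+\bigl(\beta(f_w)-\beta(f)\bigr)/s_m\le\mu(w)-\mu_{f_w}(w).
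\]
By \eqref{e:quasi}, $\E R_w\le m^{-20}\,\E\mu(w)$. Hence $\E\sum_wR_w\le m^{-20}$, and (i) fails at level $m$ with probability at most $m^{-2}$.

(ii) Let $\mathcal E_\cO$ be the set of functions whose unique maximizing measure is $\nu_\cO$, and let $h=s_m\one_{U_m(\cO)}$. Since $\mathcal E_\cO+h\subseteq\mathcal E_\cO$, inequality \eqref{e:quasi} gives
\[
\P\{f+h\in\mathcal E_\cO,\ f\notin\mathcal E_\cO\}=\P\{f+h\in\mathcal E_\cO\}-\P\{f\in\mathcal E_\cO\}\le(e^{m^{-2}}-1)\,\P\{f\in\mathcal E_\cO\}.
\]
The sets $\mathcal E_\cO$ are disjoint, so (ii) fails at level $m$ with probability $O(m^{-2})$. The Borel--Cantelli lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:shift'}]
For each $\cO$, apply Lemma~\ref{l:line} to the indicator of a tube, and use Fubini's theorem. We find that almost surely $f\in\Lock$ if $\mu$ is periodic. So fix $f$ as in Proposition~\ref{p:isolation}, and suppose that $\mu$ is not periodic. Let $K=\supp\mu$, and let $\gir$ refer to $K$.

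Write $m'=\lceil1.1m\rceil$. By \eqref{e:decay}, for large $n$ and $k\ge n$ we have $a_k\le(n/k)^4a_n$. Hence $\epsilon_n\lesssim\sum_{k\ge n}(k-n+1)a_k\lesssim n^2a_n$. Also $a_{m'}\le m^{-500\log1.1}a_m\le m^{-47.6}a_m$. Therefore
\begin{equation}\label{e:eps}
\epsilon_{m'}\le m^{-45}a_m=m^{-22}s_m\qquad\text{for large }m.
\end{equation}
Since $F=0$ on $K$, we have $F(x)\ge-\var_kF$ whenever $x$ begins with a word of $L_k(K)$.

\smallskip
\emph{Claim 1. For large $m$, if $\gir(m')\le m^{18}$, then $\gir(m')\ge2\gir(m-1)$.}

A shortest cycle of $G_{m'}(K)$ defines a periodic orbit $\cO\subseteq\Sigma$ of period $\gir(m')$, on which $F\ge-\epsilon_{m'}$. If $U_m(\cO)$ were a tube, then Lemma~\ref{l:boost}, \eqref{e:eps}, and Proposition~\ref{p:isolation}(ii) would give $\mu=\nu_\cO$. So the closed walk of $\cO$ in $G_{m-1}(K)$ repeats a vertex, and it splits into two closed walks. This proves Claim~1.

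\smallskip
\emph{Claim 2. We have $\gir(m)\le m^3$ for infinitely many $m$.}

Suppose not. Take $m$ large, and put $n=m'$ and $t=m^3$. Call $v\in L_t(K)$ \emph{ambiguous} if some other $\hat v\in L_t(K)$ has the same first $n$ and the same last $n$ symbols. Fix such a $\hat v$ for each ambiguous $v$. By Lemma~\ref{l:walk}, some word $w(v)$ of length $m$ occurs exactly once in $v$ and does not occur in $\hat v$. Let $V_w$ be the union of the cylinders $[v]$ with $w(v)=w$.

Fix $w$, and take a $\mu$-generic point $x\in K$. In some residue class modulo $t$, the times $i$ with $\sigma^ix\in V_w$ form a set of upper density $\theta\ge\mu(V_w)/t$ in $\N$. At each of these times, replace the block $v$ that starts there by $\hat v$. Call the new sequence $y$. A word of length at most $n$ that crosses the boundary of a block is unchanged. Hence all $n$-words of $y$ lie in $L(K)$, so $y\in\Sigma$, and each replacement removes exactly one occurrence of $w$.

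The sum of $F$ along a replaced block is at least $-t\epsilon_n$. Outside the replaced blocks, at distance $j$ before the next one, $y$ and $x$ agree for $j+n$ symbols. So the sum of $F$ between two replaced blocks is at least $-\epsilon_n$. A suitable limit $\nu$ of the empirical measures of $y$ therefore satisfies
\[
\nu(w)=\mu(w)-\theta,\qquad\Delta(\nu)\le(t+1)\epsilon_n\theta\le s_m\theta/2 .
\]
Thus $R_w\ge\mu(V_w)/(2t)$. By Proposition~\ref{p:isolation}(i), the ambiguous words have total measure at most $2m^{-15}$.

Let $H(k)$ be the Shannon entropy of $\mu$ on words of length $k$. A word that is not ambiguous is determined by its two ends. Hence, for large $m$,
\[
H(m^3)\le2H(n)+\log2+2m^{-15}\,t\log\card\cA\le2H(2m)+1 .
\]
Starting from a large $m_1$, put $m_{j+1}=\lfloor m_j^3/2\rfloor$. Then $H(2m_j)=O(2^j)$, while $\log m_j\gtrsim3^j$. On the other hand, return times to a word of length $k$ are at least $\gir(k)$. So its measure is at most $1/\gir(k)$, and $H(k)\ge3\log k$ for large $k$. This contradiction proves Claim~2.

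\smallskip
Take a large $N$ with $\gir(N)\le N^3$. Put $k_0=\lceil N^{1/6}\rceil$ and $k_{j+1}=(k_j+1)'$, so that $k_{j+1}\le1.2k_j$. As long as $k_{j+1}\le N$, Claim~1 applies with $m=k_j+1$ and gives $\gir(k_{j+1})\ge2\gir(k_j)$. Since $\frac56\cdot\frac{\log2}{\log1.2}>3.1$, we obtain $\gir(N)\ge N^{3.1}$, a contradiction.
\end{proof}

\section{Smooth random perturbations}\label{s:random}

In Sections~\ref{s:random}--\ref{s:proof_smooth} we fix an expanding system, $r\in\N$, and $f_0\in\Lip(X,d)$.

Let $Z_k$ be the set of points of $2^{-k}\Z^D$ within Euclidean distance $D2^{-k}$ of $X$, so that $\card Z_k\lesssim2^{Dk}$. Choose a smooth $\phi\ge0$, supported in $[-1,1]^D$, whose integer translates have sum $1$. Choose $\chi\in C_c^\infty(\R^D)$ equal to $1$ on the ball of radius $2D$. For $k\ge1$, $z\in Z_k$, and $1\le i\le D$, put
\[
\phi_{k,z}(x)=\phi(2^k(x-z)),\qquad\psi_{k,z,i}(x)=\chi(2^k(x-z))(x_i-z_i),\qquad b_k=2^{-(r+D+1)k}.
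\]
The $\psi_{k,z,i}$ have uniformly bounded Lipschitz constants. For each of the countably many periodic orbits $\cO$, choose $\varphi_\cO\in C_c^\infty(\R^D)$ that vanishes on $\cO$ and is negative on $X\setminus\cO$. Scale these functions so that their $C^r$ norms are summable.

Let $\{g_j\}$ list all the functions $b_k\phi_{k,z}$, $b_k\psi_{k,z,i}$, and $\varphi_\cO$. Then $\sum_j\|g_j\|_{C^r}<\infty$. Put $f=f_0+g$, and let
\[
W(\nu,\nu')=\sup\{\nu(h)-\nu'(h):\LIP(h)\le1\}.
\]

\begin{prop}\label{p:stable}
Let $\alpha=1/(r+4D+4)$. Almost surely $f$ has a unique maximizing measure $\mu$, and $W(\nu,\mu)\lesssim\Delta(\nu)^\alpha$ for all invariant $\nu$.
\end{prop}
\begin{proof}
Fix $k$ and $z$, and write $f=f_*+t\phi_{k,z}$, where $t$ is uniform on $[-b_k,b_k]$ and independent of $f_*$. Condition on $f_*$. The right derivative $V(t)$ of $\beta(f_*+t\phi_{k,z})$ is nondecreasing with values in $[0,1]$. For almost every $t$, all maximizing measures give $\phi_{k,z}$ the integral $V(t)$.

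Let $\epsilon=2^{-k/\alpha}$, $q=2^{-(D+1)k}$, and $h=\epsilon/q$. Suppose that $\Delta(\nu)\le\epsilon$ and $\nu(\phi_{k,z})\ge V(t)+2q$. Then
\[
hV(t+h)\ge\beta(f+h\phi_{k,z})-\beta(f)\ge h\nu(\phi_{k,z})-\epsilon\ge h(V(t)+q).
\]
In the same way, $\Delta(\nu)\le\epsilon$ and $\nu(\phi_{k,z})\le V(t)-2q$ imply $V(t-h)\le V(t)-q$. Since $\int_\R(V(t+h)-V(t-h))\,dt\le2h$, the probability that either case occurs for some $\nu$ is at most $\epsilon/(q^2b_k)=2^{-(D+1)k}$. This is summable over $k$ and $z$.

So almost surely, for large $k$ and any maximizing $\mu$, the inequality $\Delta(\nu)\le2^{-k/\alpha}$ implies $|\nu(\phi_{k,z})-\mu(\phi_{k,z})|\le2q$ for all $z$. A $1$-Lipschitz function that vanishes somewhere is within $O(2^{-k})$ of a combination of the $\phi_{k,z}$ with bounded coefficients. Hence $W(\nu,\mu)\lesssim2^{-k}+2^{Dk}q\lesssim2^{-k}$. Both assertions follow.
\end{proof}

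A \emph{test sum} with $L$ pairs and length $\ell$, based in a set $K$, is a functional
\[
\cT(h)=\sum_{i=1}^L\bigl(S_\ell h(x_i)-S_\ell h(x_i')\bigr),\qquad x_i,x_i'\in K .
\]
Put $\|\cT\|=\sup_{k,z,i}b_k|\cT(\psi_{k,z,i})|$. Let $N_K(\rho)$ be the least cardinality of a $\rho$-dense subset of $K$.

\begin{prop}\label{p:dioph}
Almost surely the following holds for every compact $K$ with $TK\subseteq K$ and $N_K(\rho)=\rho^{-o(1)}$, every $L\in\N$, and every rational $\zeta\in(0,1)$. If $\delta$ is small enough, then every test sum based in $K$, with at most $L$ pairs and length at most $\log(1/\delta)$, satisfies
\[
\|\cT\|\ge\delta^{1+\zeta}\quad\Longrightarrow\quad|\cT(f)|>\delta^{1+2\zeta}.
\]
\end{prop}
\begin{proof}
Consider the sets $Y=\bigcap_{j\ge0}T^{-j}U$, where $U$ is a finite union of open balls of radius $\Lambda^{-m}\ve_0/2$, $m\in\N$, with centers in a fixed countable dense set. There are countably many of them. Two points that visit the same balls at times $0,m,\dots,(J-1)m$ are within $\lambda^{-Jm}\ve_0$ of each other. So if $U$ consists of $I$ balls, the upper box dimension of $Y$ is at most $\log I/(m\log\lambda)$. Hence each $K$ in the statement lies in sets $Y$ of arbitrarily small upper box dimension. It thus suffices to fix $L$, $\zeta$, and one $Y$ of upper box dimension less than $\zeta/(5L(4+\log\Lambda))$, and to consider test sums based in $Y$.

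For $n\in\N$, fix a smallest $(\Lambda e^4)^{-n}$-dense subset of $Y$. For large $n$, there are at most $e^{\zeta n/2}$ test sums $\cT'$ based in it with at most $L$ pairs and length at most $n$. Suppose that $\|\cT'\|\ge e^{-(1+\zeta)n}/2$. By conditioning on all the $Y_j$ but one, we see that $|\cT'(f)|\le30e^{-(1+2\zeta)n}$ has probability $O(e^{-\zeta n})$. By the Borel--Cantelli lemma, almost surely no $\cT'$ satisfies both inequalities when $n$ is large.

Given $\cT$ and $\delta$, let $n=\lceil\log(1/\delta)\rceil$, and move the base points to the dense subset. This changes $\cT(h)$ by at most $2Lne^{-4n}\LIP(h)$. So a violation of the implication with small $\delta$ would produce an excluded $\cT'$.
\end{proof}

\section{The support of the maximizing measure}\label{s:support}

This section is deterministic. Fix $f$ satisfying the conclusion of Proposition~\ref{p:stable}. Then $\mu$ is ergodic, and $K=\supp\mu$ satisfies $TK=K$. From now on, chains and preimages are taken in $K$, and $N=N_K$.

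A closed $\rho$-chain with empirical measure $\omega$ is shadowed by a periodic orbit whose measure $\nu$ has $W(\nu,\omega)\lesssim\rho$. Since $F$ is Lipschitz and vanishes on $K$, we get $\Delta(\nu)\lesssim\rho$. Therefore
\begin{equation}\label{e:chain}
W(\omega,\mu)\lesssim\rho^\alpha .
\end{equation}
Let $q(\rho)$ be the least length of a closed $\rho$-chain.

\subsection{Exact frequencies}

\begin{lemma}[Bressaud--Quas \cite{BQ07}]\label{l:BQ}
We have $q(\rho)=\rho^{-o(1)}$ as $\rho\to0$.
\end{lemma}
\begin{proof}
Let $M_n$ be the least size of a partition of $K$ into sets whose first $n$ iterates, starting with the set itself, have diameter at most $\ve_0$. By submultiplicativity, $e^{hn}\le M_n\le e^{hn+o(n)}$ for some $h\ge0$. Take an optimal partition, and draw an arc $P\to P'$ when $T^nP$ meets $P'$. There are at least $M_{jn}$ walks through $j$ vertices. If there is no cycle of length at most $j$, Lemma~\ref{l:walk} gives $e^{hjn}\le\binom{M_n}{j}\le(eM_n/j)^j$, so $j\le e^{o(n)}$. Thus there is a cycle of length $e^{o(n)}$. It gives a closed $\lambda^{1-n}\ve_0$-chain of length $ne^{o(n)}$.
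\end{proof}

\begin{lemma}\label{l:dim}
We have $N(\rho)=\rho^{-o(1)}$ as $\rho\to0$.
\end{lemma}
\begin{proof}
Let $\omega_n$ be the empirical measure of a shortest closed $e^{-n}$-chain, and let $K_n$ be its support. By \eqref{e:chain}, $W(\omega_n,\omega_{n+1})\lesssim e^{-\alpha n}$. The atoms of $\omega_{n+1}$ have mass at least $e^{-o(n)}$. Testing with $d(\cdot,K_n)$ shows that $K_{n+1}$ lies within $e^{-\alpha n+o(n)}$ of $K_n$. So for large $n$, all $K_j$ with $j\ge n$ lie within $e^{-\alpha n/2}$ of $K_n$. The same is true of $K$, because $\omega_j\to\mu$. Finally, $\card K_n=e^{o(n)}$.
\end{proof}

Call $A\subseteq K$ \emph{$\rho$-isolated} if $d(x,y)>\rho$ for all $x\in A$ and $y\in K\setminus A$. Then $T^{-1}A$ is $\rho/\Lambda$-isolated, and $\mu(A)>0$ unless $A$ is empty. The minimal nonempty $\rho$-isolated sets are the \emph{$\rho$-components}. They form a finite partition of $K$, and each has diameter at most $3\rho N(\rho)=\rho^{1-o(1)}$.

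\begin{prop}\label{p:rigid}
Let $C_0=3/\alpha$. For all small $\rho$, every closed $\rho^{C_0}$-chain satisfies $\omega(A)=\mu(A)$ for every $\rho$-isolated set $A$.
\end{prop}
\begin{proof}
For each $\delta\le\rho^{C_0}$, fix a $\delta$-dense subset of $K$ with $N(\delta)$ points. Call a closed $(\Lambda+2)\delta$-chain of distinct points of this subset \emph{$\delta$-simple}. The function $\one_A$ is $\rho^{-1}$-Lipschitz on $K$. So by \eqref{e:chain}, a $\delta$-simple chain has $|\omega(A)-\mu(A)|\le\delta^{\alpha/2}$. Also $\omega(A)$ is rational with denominator at most $N(\delta)$.

By Lemma~\ref{l:dim}, $2\delta^{\alpha/2}<1/(N(\delta)N(\delta/2))$. Hence all $\delta$-simple and $\delta/2$-simple chains give the same value $\omega(A)$. Halving $\delta$ repeatedly shows that this value is $\mu(A)$.

Now take any closed $\delta$-chain with $\delta=\rho^{C_0}$. Moving its points to the dense subset does not change $\omega(A)$. The new chain decomposes into $\delta$-simple chains, and the result follows.
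\end{proof}

\subsection{Linear complexity}
For the rest of this section, assume that $K$ is infinite.

Fix $\rho_0$ such that the $\rho_0$-components have diameter at most $\ve_0$, and code orbits by these components. A cylinder of length $m$ has diameter at most $\lambda^{1-m}\ve_0$ and is $\rho_0\Lambda^{1-m}$-isolated. So the coding identifies $K$ with an infinite subshift, and $c(m)=\card L_m(K)$ satisfies $c(m)>m$. The Rauzy graphs are strongly connected because $\mu$ is ergodic with full support.

By Proposition~\ref{p:rigid}, a closed $e^{-n}$-chain visits every cylinder of length $m$, for some $m\gtrsim n$. So there is $c_1>0$ such that
\begin{equation}\label{e:return}
q(e^{-n})\ge c_1n\qquad\text{for large }n.
\end{equation}
In particular, return times to a ball of radius $e^{-n}$ are $\gtrsim n$, and so
\begin{equation}\label{e:upper}
\mu(B(x,e^{-n}))\lesssim1/n\qquad\text{uniformly in }x\in K.
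\end{equation}

\begin{prop}\label{p:linear}
There are a constant $C_3$ and arbitrarily large real numbers $n$ such that $\mu(B(x,e^{-n}))\ge1/(C_3n)$ for all $x\in K$.
\end{prop}
\begin{proof}
A closed walk in $G_n(K)$ gives a closed $\lambda^{1-n}\ve_0$-chain. By Proposition~\ref{p:rigid}, there is an integer $\kappa\ge2$ with the following property for all large $m$: along every closed walk in $G_{\kappa m}(K)$, each $m$-word $w$ occurs as a prefix with frequency exactly $\mu(w)$.

Let $m_k=\kappa^k$, with $k$ large. Let $Q_k$ be the least common denominator of the rational numbers $\mu(w)$, $w\in L_{m_k}(K)$. Then $Q_k$ divides $Q_{k+1}$. Each $m_k$-word has measure at least $1/Q_k$, so $c(m_k)\le Q_k$.

The length of every closed walk in $G_{m_{k+1}}(K)$ is a multiple of $Q_k$. So its vertices have \emph{phases} in $\Z/Q_k\Z$ that increase by one along each arc. By invariance, each phase has measure $1/Q_k$. Some phase contains two vertices, since otherwise $K$ would be finite. Thus
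\begin{equation}\label{e:Q}
Q_k<c(m_{k+1})\le Q_{k+1}.
\end{equation}

Let $m_{k+2}\le\ell\le Q_k$. We claim that a word of $L_\ell(K)$ is determined by its first and last $m_{k+2}$ symbols. Two words with the same ends are walks of equal length in $G_{m_{k+2}}(K)$ with the same endpoints. Complete both by the same return walk. The two closed walks contain each $m_{k+1}$-prefix equally often. So the lists of $m_{k+1}$-prefixes along the two original walks are permutations of each other. In both lists the phases start at the same value, increase by one, and never repeat. Hence the lists are equal, which proves the claim.

The phase of the last $m_{k+2}$-word is determined by the first one, and at most $Q_{k+2}/Q_k$ such words have a given phase. Therefore $c(\ell)\le Q_{k+2}^2/Q_k$.

Suppose that $Q_k\ge m_{k+7}$ for all large $k$. Taking $\ell=m_{k+7}$ and using \eqref{e:Q}, we get $Q_{k+6}\le Q_{k+2}^2/Q_k$. The integers $r_k=Q_{k+2}/Q_k\ge2$ then satisfy $r_{k+2}r_{k+4}\le r_k$. So $r_{k+2}<r_k$ for all large $k$, which is absurd.

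Hence, for infinitely many $k$, every cylinder of length $m_k$ has measure at least $1/(\kappa^7m_k)$. Define $n$ by $e^{-n}=\lambda^{1-m_k}\ve_0$.
\end{proof}

\subsection{An almost invariant signed measure}

\begin{prop}\label{p:signed}
There are a constant $C_4$ and arbitrarily small numbers $\delta=e^{-t}$, each with a signed measure $\eta$ on $K$, such that:
\begin{enumerate}
\item[(i)] $\eta(A)=0$ for every $2\delta$-isolated set $A$, but $\eta(P)\ne0$ for some $\delta/2$-component $P$;
\item[(ii)] $\eta(T^{-j}A)=\eta(A)$ whenever $A$ is $\delta/2$-isolated and $\Lambda^j\le\delta^{-1/4}$;
\item[(iii)] $\mu(B(x,\delta^5))\ge1/(C_4t)$ and $\mu(B(x,\delta^{1/4}))\le C_4/t$ for all $x\in K$.
\end{enumerate}
\end{prop}
\begin{proof}
Call a large number $m$ \emph{flat} if some shortest closed $e^{-m}$-chain has $\omega(A)=\mu(A)$ for all $\rho$-isolated sets $A$, where $\rho=e^{-2m/3}$. We first show that
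\begin{equation}\label{e:half}
q(e^{-0.6m})\le q(e^{-m})/2\qquad\text{if $m$ is flat.}
\end{equation}
For $\Lambda\rho$-components $P$ and $P'$, the set $P\cap T^{-1}P'$ is $\rho$-isolated. So the chain visits it if it is nonempty. If no component were visited twice, then $T$ would map each component into a single component. By expansion each component would be a point, and $K$ would be finite. So some component is visited twice. Its diameter is at most $\rho^{1-o(1)}$, and so the chain splits there into two closed $e^{-0.6m}$-chains. This proves \eqref{e:half}.

Take $n$ from Proposition~\ref{p:linear}. Among any $\lfloor C_3n\rfloor+1$ points of $K$, two are within $2e^{-n}$. So $q(e^{-n/5})\le C_3n$. Fix $J$ with $1.2^Jc_1>5C_3$. By \eqref{e:return} and \eqref{e:half}, the numbers $0.6^jn/5$ with $0\le j<J$ are not all flat. Let $m$ be one that is not. Put $\eta=\omega-\mu$, where $\omega$ comes from a shortest closed $e^{-m}$-chain, and let
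\[
\delta=\sup\{\rho:\eta(A)\ne0\text{ for some $\rho$-isolated set }A\}.
\]
Then (i) holds. By the choice of $m$ and by Proposition~\ref{p:rigid}, $m/C_0\le t\le2m/3$. So $5t\le n\lesssim t$, and (iii) follows from Proposition~\ref{p:linear} and \eqref{e:upper}.

If $A$ is $e^{-m}$-isolated, then $Tx_i\in A$ exactly when $x_{i+1}\in A$, where $(x_i)$ is the chain. Hence $\eta(T^{-1}A)=\eta(A)$. Since $e^{-m}\le\delta^{3/2}$, iterating this identity gives (ii).
\end{proof}

\section{Proof of Theorem~\ref{t:smooth'}}\label{s:proof_smooth}

\begin{proof}[Proof of Theorem~\ref{t:smooth'}]
By Lemma~\ref{l:line}, applied to each $\varphi_\cO$, almost surely $f\in\Lock$ if $f$ has a periodic maximizing measure. Fix $f$ satisfying the conclusions of Propositions~\ref{p:stable} and~\ref{p:dioph}, and suppose that $K=\supp\mu$ is infinite. Take a sequence $\delta=e^{-t}\to0$, with $\eta$ and $P$ as in Proposition~\ref{p:signed}. We will construct test sums that contradict Proposition~\ref{p:dioph}. All estimates below are for large $t$.

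\smallskip
\emph{Step 1: a gap between scales.} Let $n=\lfloor t/(8\log\Lambda)\rfloor$, so that $\Lambda^n\le\delta^{-1/8}$. Fix an orbit segment $(p_j)_{|j|\le n}$ in $K$ with $p_0\in P$. Let $\Omega$ be the set of orbit segments $y=(y_j)_{|j|\le n}$ in $K$ with $d(y_n,p_n)\le\delta^{1/2}$.

Choose a maximal subset $\Omega_0\subseteq\Omega$ whose initial points are $\delta^4$-separated. The balls of radius $\delta^5$ about these points are disjoint and lie in $T^{-2n}B(p_n,\delta^{1/4})$. So $\card\Omega_0\le C_4^2$ by Proposition~\ref{p:signed}(iii). Every $y\in\Omega$ stays within $\delta^3$ of some \emph{representative} in $\Omega_0$ at all times.

For $y,y'\in\Omega$, let $\tau=\tau(y,y')$ be the least $j\ge-n$ such that $d(y_i,y_i')\le\ve_0$ for all $i\in[j,n]$. From time $\tau$ on, the distance is at most $2\delta^{1/2}$, and each step multiplies it by a factor in $[\lambda,\Lambda]$. Put $\tau^+=\max\{\tau,0\}$, and define $\varkappa=\varkappa(y,y')$ by
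\[
\delta^{\varkappa}=\max\{d(y_{\tau^+},y'_{\tau^+}),\,\delta^2\}.
\]
Passing to representatives does not change $\tau$, and it changes $\varkappa$ by $o(1)$.

Pass to a subsequence along which $\card\Omega_0$ is constant and, after labeling $\Omega_0$, the numbers $\tau/t$ and $\varkappa$ converge for each pair. There are finitely many limits. So there is $\gamma\in(0,1/4)$ such that, uniformly in $y,y'\in\Omega$,
\begin{gather}
|\tau|=o(t)\quad\text{or}\quad|\tau|>\gamma t,\label{e:gap1}\\
\varkappa=1+o(1)\quad\text{or}\quad|\varkappa-1|>\gamma.\label{e:gap2}
\end{gather}
Fix a rational $\zeta$ with $0<\zeta\le\gamma\log\lambda/(16\log\Lambda)$, and put
\[
\ell=\Bigl\lfloor\frac{\gamma t}{4\log\Lambda}\Bigr\rfloor,\qquad s=\lfloor\epsilon t\rfloor .
\]
The constant $\epsilon\in(0,\gamma)$ is chosen last. We take it so small that $2s\le\ell$ and that each factor of the form $e^{O(s)}$ below is at most $\delta^{-\zeta}$. The constants in these exponents do not depend on $\epsilon$.

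\smallskip
\emph{Step 2: futures.} Let $\Xi=K\cap B(p_s,\delta^{1-\gamma})$. Every orbit segment $(y_j)_{|j|\le n}$ in $K$ with $y_s\in\Xi$ belongs to $\Omega$. Two such segments have $\tau\le s$, so $\tau^+=o(t)$ by \eqref{e:gap1}. By \eqref{e:gap2}, the distance between any two points of $\Xi$ therefore lies in
\[
[0,\delta^{1+\gamma/2}]\ \cup\ (2\delta,\Lambda^{2s}\delta]\ \cup\ (\delta^{1-\gamma},\infty).
\]
Comparing with $p_s$ shows that $\Xi\subseteq B(p_s,\Lambda^{2s}\delta)$. So the third range does not occur, $\diam\Xi\le\Lambda^{2s}\delta$, and $\Xi$ is $\delta^{1-\gamma}/2$-isolated.

It follows that $\Xi$ splits into finitely many sets of diameter at most $\delta^{1+\gamma/2}$, each of which is $2\delta$-isolated. We call them \emph{futures}. By Proposition~\ref{p:signed}(i), $\eta(\ff)=0$ for each future $\ff$.

\smallskip
\emph{Step 3: pasts.} For $x,x'\in T^{-\ell}\Xi$, write $x\sim x'$ if $d(T^ix,T^ix')\le\ve_0$ for $0\le i\le\ell$. In that case
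\begin{equation}\label{e:contract}
d(T^{\ell-j}x,T^{\ell-j}x')\le\lambda^{-j}d(T^\ell x,T^\ell x')\le\lambda^{-j}\Lambda^{2s}\delta\qquad(0\le j\le\ell).
\end{equation}
So $\sim$ is an equivalence relation. We call its classes \emph{pasts}.

Write $x=y_{s-\ell}$ and $x'=y'_{s-\ell}$ with $y,y'\in\Omega$. If $y$ and $y'$ have the same representative, then $x\sim x'$. So there are at most $C_4^2$ pasts. If $x\not\sim x'$, then $s-\ell<\tau\le s$, and \eqref{e:gap1} gives $|\tau|=o(t)$. At time $\tau-1\in[-s,s]$ the distance exceeds $\ve_0$. Therefore
\begin{equation}\label{e:sep}
d(T^{\ell-2s}x,T^{\ell-2s}x')\ge\Lambda^{-2s}\ve_0\qquad\text{if }x\not\sim x'.
\end{equation}
Recall that $\Lambda^\ell\le\delta^{-\gamma/4}$. Distinct pasts are thus at distance at least $\delta^{\gamma/4}\ve_0$, and $T^{-\ell}\Xi$ is $\delta^{1-3\gamma/4}/2$-isolated. Hence each past $\fp$ is $2\delta$-isolated, and $\eta(\fp)=0$.

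\smallskip
\emph{Step 4: a cycle.} Put $\eta(\fp,\ff)=\eta(\fp\cap T^{-\ell}\ff)$. By Steps~2 and~3 and Proposition~\ref{p:signed}(ii),
\[
\sum_\ff\eta(\fp,\ff)=\eta(\fp)=0,\qquad\sum_\fp\eta(\fp,\ff)=\eta(\ff)=0 .
\]
We check that these numbers are not all zero. Since $\diam P\le\delta^{1-o(1)}$, we have $T^sP\subseteq\Xi$. If $x$ and $x'$ lie in the same set $\fp\cap T^{-\ell}\ff$, then \eqref{e:contract} gives $d(T^{\ell-s}x,T^{\ell-s}x')\le\delta^{1+\gamma/2}\le\delta/2$. So $T^{-(\ell-s)}P$ is a union of such sets. Its mass is $\eta(P)\ne0$.

Join $\fp$ to $\ff$ when $\eta(\fp,\ff)\ne0$. This bipartite graph has an edge and has no vertex of degree one. So it contains a cycle with distinct vertices $\fp_1,\ff_1,\dots,\fp_L,\ff_L$, where $2\le L\le C_4^2$. With indices modulo $L$, choose
\[
x_i\in\fp_i\cap T^{-\ell}\ff_i,\qquad x_i'\in\fp_i\cap T^{-\ell}\ff_{i-1}.
\]
Let $\cT$ be the test sum of length $\ell$ with these pairs. On $K$ we have $f=\beta(f)+u\circ T-u$, with $u$ Lipschitz. Hence
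\[
\cT(f)=\sum_i\bigl(u(T^\ell x_i)-u(T^\ell x_{i+1}')\bigr)-\sum_i\bigl(u(x_i)-u(x_i')\bigr).
\]
Both $T^\ell x_i$ and $T^\ell x'_{i+1}$ lie in $\ff_i$. By \eqref{e:contract} and $\lambda^{-\ell}\lesssim\delta^{4\zeta}$,
\begin{equation}\label{e:small}
|\cT(f)|\lesssim\delta^{1+\gamma/2}+\lambda^{-\ell}\Lambda^{2s}\delta\lesssim\delta^{1+3\zeta}.
\end{equation}

\smallskip
\emph{Step 5: a smooth function detects the cycle.} Let $v=T^{\ell-2s}x_1$ and $v'=T^{\ell-2s}x_1'$. Their images under $T^{2s}$ lie in different futures, so
\[
\Lambda^{-2s}\delta\le d(v,v')\le\Lambda^{2s}\delta .
\]
Fix a constant $R>4\log\Lambda$ with $\lambda^{c_1R/2}>\Lambda^4$. In particular $c_1R/2>2$. Choose $k$ with $2^{-k}\le e^{-Rs}<2^{1-k}$. Let $z\in Z_k$ be a point nearest to $v$, and choose a coordinate in which $v$ and $v'$ differ most. The corresponding function $\psi$ among the $\psi_{k,z,i}$ is affine near $v$ and $v'$, so
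\[
|\psi(v)-\psi(v')|\gtrsim\Lambda^{-2s}\delta .
\]
This is the term $(i,j)=(1,2s)$ of
\[
\cT(\psi)=\sum_{i=1}^L\sum_{j=1}^\ell\bigl(\psi(T^{\ell-j}x_i)-\psi(T^{\ell-j}x_i')\bigr).
\]

Consider any other nonzero term. The support of $\psi$ has diameter $O(e^{-Rs})$, so $d(T^{\ell-j}x_i,v)\lesssim e^{-Rs}$. By \eqref{e:sep}, $j\ne2s$. Apply $T^{\min\{j,2s\}}$ to these two points. One image lies in $\Xi$. The other is a point $w\in K$ with $T^{|j-2s|}w\in\Xi$. Therefore
\[
d(T^{|j-2s|}w,w)\le O(\Lambda^{2s}e^{-Rs})+\diam\Xi\le e^{-Rs/2}.
\]
By \eqref{e:return}, $|j-2s|\ge c_1Rs/2>2s$, and so $j>c_1Rs/2$. By \eqref{e:contract}, all these terms together contribute
\[
O\bigl(\lambda^{-c_1Rs/2}\Lambda^{2s}\delta\bigr)=o(\Lambda^{-2s}\delta).
\]
We conclude that
\[
\|\cT\|\ge b_k|\cT(\psi)|\ge e^{-O(s)}\delta\ge\delta^{1+\zeta}.
\]

In view of \eqref{e:small} and Lemma~\ref{l:dim}, this contradicts Proposition~\ref{p:dioph}. So $K$ is finite, and the ergodic measure $\mu$ is periodic.
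\end{proof}

\section{Proof of Proposition~\ref{p:poly}}\label{s:poly}

\begin{proof}[Proof of Proposition~\ref{p:poly}]
Let $K$ be the subshift of the primitive substitution $\xi(0)=0011$, $\xi(1)=0101$, and let $\mu$ be an invariant probability measure on $K$. For each $k$, a point of $K$ consists of a partial block followed by \emph{$k$-blocks} $\xi^k(0)$ and $\xi^k(1)$.

The word $00$ occurs only at the start of a $1$-block, and every $2$-block begins with it. So a window of bounded length determines the $1$-blocks. By desubstitution and induction, the first $O(4^k)$ symbols of a point determine the positions of its $k$-blocks. In particular, the period of a periodic point in $K$ would be divisible by every $4^k$. So $K$ has no periodic points.

Let $h$ depend only on the first $4^k$ symbols. Every $(k+1)$-block is followed by $\xi^k(0)$, so the Birkhoff sum of $h$ over it depends only on its type. Every $(k+2)$-block contains two $(k+1)$-blocks of each type. Hence the sum of $h-\mu(h)$ over every $(k+2)$-block is zero.

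For $x\in K$, let $v(x)$ be the sum of $h-\mu(h)$ from $x$ up to the start of the next $(k+2)$-block. Then $h-\mu(h)=v-v\circ\sigma$ on $K$, and $|v|\lesssim4^k\|h\|_\infty$. Moreover $v$ depends only on the first $n_k=C4^k$ symbols, for an absolute integer constant $C$. Extend $v$ to $\Sigma$ as a function of these symbols, with value zero on words outside $L(K)$.

Let $E_k$ be the set of points whose prefix of length $2n_k$ is not in $L(K)$. The function $S_{n_k}(h-\mu(h)-v+v\circ\sigma)$ vanishes outside $E_k$. By telescoping, it is $O(n_k\|h\|_\infty)$ everywhere. Integrating gives
\begin{equation}\label{e:level}
|\nu(h)-\mu(h)|\lesssim\|h\|_\infty\,\nu(E_k)\qquad\text{for all invariant }\nu .
\end{equation}

Any $h\in\Lip(\Sigma,d_{\ba})$ is a sum $\sum_{k\ge0}h_k$, where $h_k$ depends only on the first $4^k$ symbols and $\|h_k\|_\infty\lesssim4^{-sk}\|h\|_{\Lip}$. On $E_k$ we have $d_{\ba}(\cdot,K)\gtrsim4^{-sk}$. Hence $\sum_k4^{-sk}\one_{E_k}\lesssim d_{\ba}(\cdot,K)$, and \eqref{e:level} gives
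\[
|\nu(h)-\mu(h)|\le C'\|h\|_{\Lip}\int d_{\ba}(\cdot,K)\,d\nu
\]
with $C'$ depending only on $s$. If $\|h\|_{\Lip}<1/C'$, then every maximizing measure of $h-d_{\ba}(\cdot,K)$ is therefore supported in $K$, and is not periodic.
\end{proof}

We do not know whether \eqref{e:decay} can be weakened to $n(1-a_{n+1}/a_n)\to\infty$. We also leave open the analog of Theorem~\ref{t:smooth} for Axiom~A diffeomorphisms, where Step~5 would have to detect second-order effects.

\begin{thebibliography}{HLMXZ}
\bibitem[As83]{As83} P.~Assouad, \emph{Plongements lipschitziens dans $\R^n$}, Bull. Soc. Math. France \textbf{111} (1983).
\bibitem[B+15]{B+15} V.~Berth\'e, C.~De~Felice, F.~Dolce, J.~Leroy, D.~Perrin, C.~Reutenauer, and G.~Rindone, \emph{Acyclic, connected and tree sets}, Monatsh. Math. \textbf{176} (2015).
\bibitem[Boc18]{Boc18} J.~Bochi, \emph{Ergodic optimization of Birkhoff averages and Lyapunov exponents}, Proc. ICM 2018; arXiv:1712.01612.
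\bibitem[BZ16]{BZ16} J.~Bochi and Y.~Zhang, \emph{Ergodic optimization of prevalent super-continuous functions}, Int. Math. Res. Not. (2016); arXiv:1501.00961.
\bibitem[Bou01]{Bou01} T.~Bousch, \emph{La condition de Walters}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{34} (2001).
\bibitem[BQ07]{BQ07} X.~Bressaud and A.~Quas, \emph{Rate of approximation of minimizing measures}, Nonlinearity \textbf{20} (2007).
\bibitem[Co16]{Co16} G.~Contreras, \emph{Ground states are generically a periodic orbit}, Invent. Math. \textbf{205} (2016).
\bibitem[CLT01]{CLT01} G.~Contreras, A.~O.~Lopes, and Ph.~Thieullen, \emph{Lyapunov minimizing measures for expanding maps of the circle}, Ergodic Theory Dynam. Systems \textbf{21} (2001).
\bibitem[DLZ24]{DLZ24} J.~Ding, Z.~Li, and Y.~Zhang, \emph{On the prevalence of the periodicity of maximizing measures}, Adv. Math. \textbf{438} (2024).
\bibitem[GSZ25]{GSZ25} R.~Gao, W.~Shen, and R.~Zhang, \emph{Typicality of periodic optimization over an expanding circle map}, arXiv:2501.10949.
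\bibitem[HKL26]{HKL26} Z.~Hao, I.~Koval, and Z.~Li, \emph{Prevalence of the periodicity of maximizing measures}, arXiv:2611.34744.
\bibitem[HLMXZ]{HLMXZ} W.~Huang, Z.~Lian, X.~Ma, L.~Xu, and Y.~Zhang, \emph{Ergodic optimization theory for a class of typical maps}, arXiv:1904.01915.
\bibitem[HO96]{HO96} B.~R.~Hunt and E.~Ott, \emph{Optimal periodic orbits of chaotic systems}, Phys. Rev. Lett. \textbf{76} (1996).
\bibitem[HSY92]{HSY92} B.~R.~Hunt, T.~Sauer, and J.~A.~Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. \textbf{27} (1992).
\bibitem[JLS26]{JLS26} Y.~Jiang, Z.~Li, and Y.~Sun, \emph{Typical periodic optimization and freezing phase transition: Dini potentials and beyond}, arXiv:2610.31327.
\bibitem[Mo21]{Mo21} I.~D.~Morris, \emph{Prevalent uniqueness in ergodic optimisation}, Proc. Amer. Math. Soc. \textbf{149} (2021).
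\bibitem[MVV87]{MVV87} K.~Mulmuley, U.~V.~Vazirani, and V.~V.~Vazirani, \emph{Matching is as easy as matrix inversion}, Combinatorica \textbf{7} (1987).
\bibitem[PU10]{PU10} F.~Przytycki and M.~Urba\'nski, \emph{Conformal Fractals: Ergodic Theory Methods}, Cambridge Univ. Press, 2010.
\bibitem[Ts01]{Ts01} M.~Tsujii, \emph{Fat solenoidal attractors}, Nonlinearity \textbf{14} (2001).
\bibitem[YH99]{YH99} G.~Yuan and B.~R.~Hunt, \emph{Optimal orbits of hyperbolic systems}, Nonlinearity \textbf{12} (1999).
\end{thebibliography}

\end{document}
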